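\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Universality of the Derrida--Retaux transition on Galton--Watson trees, and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article deals with the recursion
\[
X_{n+1}=\big(X_n^{(1)}+\dots+X_n^{(\nu)}-Z\big)^+
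\]
for a random offspring number $\nu$, a bounded random decrement $Z$ and real-valued initial data. In this generality neither an exact invariant nor a formula for the critical point $p_c$ is known. Assuming that the generating function of $\nu$ diverges at its radius of convergence and that the initial law has a tilted third moment, we prove that the free energy equals $\exp(-(K+o(1))(p-p_c)^{-1/2})$ and that the critical system has a universal self-similar profile. We show that this singularity can fail if $\nu$ only has an exponential moment, and we determine exactly when $p_c>0$. The proof treats the recursion as a perturbation of a coagulation equation that is solvable by Laplace transform.
\end{abstract}

\section{Introduction}

In the model of Derrida and Retaux \cite{DR} the depinning of a line in a strongly disordered medium is described by a sequence of non-negative random variables $X_n$. On a Galton--Watson tree their laws are determined by
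\begin{equation}\label{rec}
X_{n+1}\overset{d}{=}\big(X_n^{(1)}+\dots+X_n^{(\nu)}-Z\big)^+ .
\end{equation}
Here all variables on the right are independent, the $X_n^{(i)}$ are copies of $X_n$, and $\nu\in\{0,1,2,\dots\}$ has mean $m\in(1,\infty)$. The original model has $\nu=2$ and $Z=1$. Random $\nu$ was introduced by Hu and Shi \cite{HS}, and random $Z$ is considered by Alsmeyer, Hu and Mallein \cite{AHM}. We take $Z$ positive and bounded, so that after a change of units
\[
0<Z\le 1 .
\]

Fix a random variable $Y>0$ and let $X_0$ have the law $(1-p)\delta_0+p\,\PP_Y$. Since $m\E X_n-1\le \E X_{n+1}\le m\E X_n$, the free energy $\FF=\lim_n m^{-n}\E X_n$ exists and
\begin{equation}\label{sandwich}
m^{-n}\Big(\E X_n-\frac1{m-1}\Big)\le \FF\le m^{-n}\E X_n\qquad\text{for all }n .
\end{equation}
It is non-decreasing in $p$. We put $p_c=\inf\{p:\FF(p)>0\}$, with $\inf\emptyset=1$. The central prediction for this model is that, whenever the transition is non-trivial, it has the universal form
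\begin{equation}\label{conj}
\FF(p)=\exp\Big(-\frac{K+o(1)}{(p-p_c)^{1/2}}\Big)\qquad\text{as }p\downarrow p_c
\end{equation}
with some $K\in(0,\infty)$; see \cite{DR}, and \cite{HS} for Galton--Watson trees.

The known results rest on special algebraic structure. If $\nu$ is constant, $Z=1$ and $Y$ is integer-valued, Collet, Eckmann, Glaser and Martin \cite{CEGM} found a quantity that evolves multiplicatively and determines $p_c$. With its help the critical system was studied in \cite{CDHLS,CHS}, and $\log(1/\FF)=(p-p_c)^{-1/2+o(1)}$ was proved in \cite{CDDHLS}. This structure is lost when $\nu$ or $Z$ is random or $Y$ is real-valued. For general $\nu$ the asymptotics in \cite{HS} concern the case $p_c=0$. The conjectured singularity has been confirmed for geometric $\nu$ and initial laws in an invariant two-parameter family \cite{AHM}; see also \cite{LZ}, and \cite{HMP} for a solvable model in continuous time.

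Our aim is to decide whether \eqref{conj} holds without any such structure. Let $\Phi(s)=\E s^\nu$ and let $s_*\in[1,\infty]$ be its radius of convergence. We define $\theta>0$, $\mu$ and $\sigma$ by
\[
m\,\E\,\ee^{-\theta Z}=1,\qquad \mu=m\,\E[Z\ee^{-\theta Z}],\qquad \sigma=\frac{\E[\nu(\nu-1)]}{m}.
\]
For the offspring law we assume that
\begin{equation}\label{A1}
s_*>1\qquad\text{and}\qquad \Phi(s)\to\infty\quad\text{as }s\uparrow s_* .
\end{equation}
This holds for all bounded, Poisson, geometric and negative binomial laws. For the initial law we assume that
\begin{equation}\label{A2}
\E[Y^3\ee^{\theta Y}]<\infty\qquad\text{and}\qquad p_c<1 .
\end{equation}
The second condition only says that there is a transition. By \eqref{sandwich} it holds if $\E Y>1/(m-1)$. Our main result is the following.

\begin{theorem}\label{T:main}
Assume \eqref{A1} and \eqref{A2}. Then $p_c>0$, and \eqref{conj} holds with
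\begin{equation}\label{Kformula}
K=\frac{2\pi\log m}{\mu}\,\lim_{n\to\infty}\bigg(\frac{\E[X_n^3\ee^{\theta X_n}]}{6\,\partial_p\E[X_n\ee^{\theta X_n}]}\bigg)^{1/2}\bigg|_{p=p_c}\in(0,\infty).
\end{equation}
Moreover, for $p=p_c$ and every $z\ge0$,
\begin{equation}\label{critlimit}
\lim_{n\to\infty}n\big(\E\,\ee^{(\theta-z/n)X_n}-1\big)=\frac{4}{\sigma(2+\mu z)} .
\end{equation}
\end{theorem}

Two further results concern the role of the offspring law. The first one assumes neither \eqref{A1} nor \eqref{A2}.

\begin{theorem}\label{T:pc}
We have $p_c>0$ if and only if $s_*>1$ and $\E[Y\ee^{\theta Y}]<\infty$.
\end{theorem}

One might therefore expect that $s_*>1$ is also all that \eqref{conj} requires of $\nu$. This is false.

\begin{theorem}\label{T:counter}
Let $Z=1$ and $Y=2$. There is an offspring law on $\{2,3,\dots\}$ with $s_*>1$ such that $0<p_c<1$ and, for some $c>0$ and all small $p-p_c>0$,
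\[
\FF(p)\le\exp\Big(-\frac{c}{p-p_c}\Big).
\]
\end{theorem}

\begin{remark}
The third moment in \eqref{A2} cannot be dropped either, since heavier tails change the exponent $1/2$ already on regular trees \cite{CDDHLS}. Unbounded decrements are not treated here.
\end{remark}

Our strategy has parallels with the work of Niethammer, Throm and Vel\'azquez \cite{NTV} on self-similar profiles of Smoluchowski's equation with nearly constant kernel. They factor out the critical exponential and regard the problem as a perturbation of a coagulation equation that the Laplace transform solves. They then estimate solutions, and differences of solutions, only through weighted bounds on the transform and its first derivatives, and deal separately with a boundary layer at the origin. Our proof has a similar outline. The small parameter is not given in advance here. It is the inverse of the scale that the solution has reached, and we have to prove that it becomes small.

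The plan of the article is this. Section~\ref{S:ideas} rewrites \eqref{rec} in Laplace variables and describes the solvable equation. In Section~\ref{S:main} we state the key estimates, Propositions~\ref{P:expl}--\ref{P:limit}, and deduce Theorems~\ref{T:main} and~\ref{T:pc}. These estimates are proved in Sections~\ref{S:expl}--\ref{S:limit}. The steps that replace the missing algebraic structure are in Sections~\ref{S:cones}--\ref{S:diff}. The example of Theorem~\ref{T:counter} is constructed in the Appendix.

\section{Main ideas, basic definitions and notation}\label{S:ideas}

Constants $c,C>0$ may change from line to line and may depend on the laws of $\nu$, $Z$ and $Y$. We often use that \eqref{rec} preserves the stochastic order.

\subsection{Rewriting the recursion}

Let $S_n=X_n^{(1)}+\dots+X_n^{(\nu)}$ and
\[
u_n(\lambda)=\E\,\ee^{\lambda X_n}-1,\qquad \kappa(\lambda)=m\,\E\,\ee^{-\lambda Z},\qquad \Psi(u)=\frac{\Phi(1+u)-1}{m}.
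\]
From $\ee^{\lambda(S-Z)^+}-1=\ee^{-\lambda Z}(\ee^{\lambda S}-1)-\ee^{-\lambda Z}(\ee^{\lambda(S\wedge Z)}-1)$ we obtain
\begin{equation}\label{urec}
u_{n+1}(\lambda)=\kappa(\lambda)\Psi(u_n(\lambda))-q_n(\lambda),\qquad q_n(\lambda)=\lambda\,\E\int_0^{S_n\wedge Z}\ee^{\lambda(x-Z)}\dd x .
\end{equation}
For $\lambda>0$ this holds in $[0,\infty]$. It holds for complex $\lambda$ with $\Re\lambda>0$ as soon as $\Psi(u_n(\Re\lambda))<\infty$. Derivatives of $u_n$ at $\theta$ are taken from the left.

If $s_*>1$, then $\Psi(u)=u+\frac\sigma2u^2+\dots$ has non-negative coefficients and radius of convergence $s_*-1$, and $\sigma>0$. We write $\tilde\PP$ for a probability under which $Z$ has the tilted law $m\ee^{-\theta z}\PP(Z\in\mathrm dz)$. Then $\kappa(\theta-s)=\tilde\E\,\ee^{sZ}$ and $\mu=\tilde\E Z$.

\subsection{The solvable equation}

For a large scale $N$ and $n=\lfloor Nt/\mu\rfloor$ we put
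\begin{equation}\label{FN}
F_N(t,z)=\frac{\sigma N}{\mu}\,u_n\Big(\theta-\frac zN\Big).
\end{equation}
Let $f_N(t)$ be the image of the measure $\frac{\sigma N}{\mu}(\ee^{\theta x}-1)\PP(X_n\in\mathrm dx)$ under $x\mapsto x/N$. For $0\le z\le\theta N/2$ we have
\begin{equation}\label{fN}
0\le\int\ee^{-zx}f_N(t,\mathrm dx)-F_N(t,z)\le Cz\,\E X_n\le \frac{Cz}{N}F_N(t,z)
\end{equation}
whenever $F_N(t,z)$ is finite. As $N\to\infty$, \eqref{urec} formally becomes
\begin{equation}\label{riccati}
F(t,z)-F(s,z)=\int_s^t\big(zF+\tfrac12F^2\big)(r,z)\dd r-\big(Q(t)-Q(s)\big),
\end{equation}
where $Q$ is non-decreasing and independent of $z$. This is the Laplace transform of $\partial_tf=\partial_xf+\frac12f*f$ on $x>0$, a coagulation equation with constant kernel, drift and no loss term. Derrida and Retaux derived it for their model and found the solutions
\begin{equation}\label{explicit}
f^*(t,x)=(\ell^2+\iota)\ee^{-\ell x},\qquad F^*(t,z)=\frac{\ell^2+\iota}{z+\ell},\qquad \ell(t)=\begin{cases}2/t,&\iota=0,\\ \cot(t/2),&\iota=1,\end{cases}
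\end{equation}
for which $(Q^*)'=\ell^2+\iota$; see \cite{DR,CDDS}. The first one is self-similar. The second one explodes at $t=2\pi$.

\subsection{The boundary layer at $x=0$}

The term $q_n$ is determined by the law of $X_n\wedge1$. It thus lives in a layer of width $1/N$ that $F_N$ does not resolve. In the integer case with $Z=1$ it is a multiple of $1-\ee^{-\lambda}$ and can be eliminated from \eqref{urec}, but in general this is impossible. We only use its sign, its monotonicity with respect to $S_n$, and the following consequences of $Z\le1$. The function $q_n$ is entire, $0\le q_n(\lambda)\le1$ for $\lambda>0$, and
\begin{equation}\label{layer}
|q_n^{(j)}(\lambda)|\le C\,\E[S_n\wedge Z]\le C\,q_n(\lambda')\qquad\text{for } 0\le j\le3,\quad\lambda'\in[\theta/2,\theta],
\end{equation}
uniformly for $\lambda$ in a bounded subset of $\C$.

\subsection{Measuring the distance from criticality}

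We will control the solution through
\[
a_n=u_n(\theta),\qquad b_n=u_n'(\theta)=\E[X_n\ee^{\theta X_n}],\qquad d_n=b_n-\frac\mu\sigma
\]
and through the weighted remainder of the transform on the line $\Re\lambda=\theta$,
\[
R_n(\xi)=\frac{\xi b_n-\Im u_n(\theta+\im\xi)}{\xi^3}=\frac{\E[\ee^{\theta X_n}(\xi X_n-\sin\xi X_n)]}{\xi^3},\qquad r_n=R_n(0)=\tfrac16\E[X_n^3\ee^{\theta X_n}].
\]
Note that $0\le R_n(\xi)\le\min\{r_n,2b_n\xi^{-2}\}$. The integrating factor of the linearised recursion is
\[
\Pi_n=\prod_{j<n}A_j,\qquad A_j=\Psi'(a_j)\ge1+\sigma a_j .
\]

\begin{lemma}\label{L:p}
Let $\E[Y^3\ee^{\theta Y}]<\infty$ and $p_0\in(0,1)$. Fix $n$ and suppose that $a_j<s_*-1$ at $p_0$ for all $j<n$. Then $a_n$, $b_n$, $r_n$ are finite near $p_0$, the functions $a_n$ and $b_n$ are differentiable in $p$ at $p_0$, and $R_n(\xi)\to r_n|_{p_0}$ as $(p,\xi)\to(p_0,0)$. If $a_n>0$ at $p_0$, then $\partial_pa_n>0$ there.
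\end{lemma}

\begin{proof}
We realise $X_n$ on a tree of height $n$. Given the tree and all copies of $Y$ and $Z$, it is a non-decreasing function of independent Bernoulli($p$) variables attached to generation $n$. Their number has finite mean. By Russo's formula, $q_j(\theta)$ and $q_j'(\theta)$ are therefore differentiable in $p$, being expectations of bounded functions. Finiteness and differentiability now follow by induction from \eqref{urec} and its derivatives in $\lambda$. The limit of $R_n$ follows by dominated convergence in the monotone coupling. Finally, the conditional expectation of $\ee^{\theta X_n}$ has a positive derivative at $p_0$ unless $X_n$ vanishes for all values of the Bernoulli variables. Fatou's lemma gives the last claim.
\end{proof}

\section{Behaviour near the critical point}\label{S:main}

\subsection{Main estimates}

The first two estimates hold for an arbitrary law of $X_0$, with constants that depend only on $\nu$ and $Z$. They can thus be applied to the law of $X_n$, whose free energy is $m^n\FF$.

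\begin{proposition}[Explosion criterion]\label{P:expl}
For $h\ge2$ let $M(h)=\E[\ee^{\theta X_0};\,h\le X_0\le2h]$.
\begin{itemize}
\item[(a)] There is $C_1$ such that $M(h)\ge C_1h$ implies $\FF\ge m^{-C_1h}$.
\item[(b)] If $\sigma<\infty$, there is $C_2$ such that $M(h)\ge C_2/h$ implies $\FF\ge m^{-C_2h}$.
\end{itemize}
\end{proposition}

The next result takes the place of an exact formula for the critical manifold.

\begin{proposition}[Invariant cones]\label{P:cones}
Let $s_*>1$. There is $L$ with the following properties.
\begin{itemize}
\item[(a)] If $d_k+La_k<0$ for some $k$, then $\FF=0$.
\item[(b)] If $\FF=0$, then $\sup_na_n<\infty$ and $d_n\le La_n$ for all $n$.
\end{itemize}
\end{proposition}

In the remaining three propositions we assume \eqref{A1} and \eqref{A2}.

\begin{proposition}[Smallness of the critical solution]\label{P:crit}
For $p=p_c$ we have $a_n>0$ for all $n$, $\sup_na_n<s_*-1$, and
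\[
a_n+|d_n|\le \frac Cn,\qquad cn^2\le\Pi_n\le Cn^2\qquad\text{for }n\ge1 .
\]
Moreover, the limit $D=\lim_nr_n/\Pi_n$ exists in $(0,\infty)$.
\end{proposition}

\begin{proposition}[Difference of two solutions]\label{P:diff}
The limit $\gamma=\lim_n\Pi_n^{-1}\partial_pb_n|_{p=p_c}$ exists in $(0,\infty)$. There is $t_0>0$ such that for $p=p_c+\eps$, small $\eps>0$ and $1\le n\le t_0\eps^{-1/2}$, the numbers $a_n$ lie in a fixed compact subset of $[0,s_*-1)$ and
\begin{equation}\label{near}
a_n\le\frac Cn,\qquad|d_n|\le C\Big(\frac1n+\eps n^2\Big),\qquad cn^2\le\Pi_n\le Cn^2 .
\end{equation}
If $\eps\to0$ and $n\eps^{1/2}\to t\in(0,t_0)$, then
\begin{equation}\label{transversal}
\limsup\Big|\frac{d_n}{\eps\Pi_n}-\gamma\Big|\le Ct^2 .
\end{equation}
\end{proposition}

\begin{proposition}[Scaling limit]\label{P:limit}
Let $F^*$ be given by \eqref{explicit}.
\begin{itemize}
\item[(a)] Let $p=p_c$ and $\iota=0$. Then $F_N(t,z)\to F^*(t,z)$ as $N\to\infty$ for all $t>0$ and $z\ge0$.
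\item[(b)] Let $p=p_c+\eps$, $N=(D/(\gamma\eps))^{1/2}$ and $\iota=1$. For each $t\in(0,2\pi)$ and all sufficiently large real $z$ we have $F_N(t,z)\to F^*(t,z)$ as $\eps\downarrow0$.
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem~\ref{T:pc}}

If $s_*>1$ and $\E[Y\ee^{\theta Y}]<\infty$, then $d_0+La_0\to-\mu/\sigma$ as $p\to0$. Proposition~\ref{P:cones}(a) gives $p_c>0$.

Conversely, let $\FF(p)=0$ for some $p>0$. Proposition~\ref{P:expl}(a), applied to $X_1$ on dyadic intervals, gives $u_1(\theta/2)<\infty$. Since $u_0(\theta/2)>0$, \eqref{urec} forces $s_*>1$. Then $b_0<\infty$ by Proposition~\ref{P:cones}(b). \qed

\subsection{Proof of Theorem~\ref{T:main}}

We have $p_c>0$ by Theorem~\ref{T:pc}, and \eqref{critlimit} is Proposition~\ref{P:limit}(a) with $N=n$ and $t=\mu$.

Now let $p=p_c+\eps$ and $N=(D/(\gamma\eps))^{1/2}$. Fix $t\in(\pi,2\pi)$ and put $n=\lfloor Nt/\mu\rfloor$. By Proposition~\ref{P:limit}(b) and \eqref{fN} we have $\E X_n\to0$. Hence $\FF\le m^{-n}$ for small $\eps$, by \eqref{sandwich}.

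By \eqref{fN} and the continuity theorem for Laplace transforms \cite[Section~XIII.1]{Fe}, $f_N(t)$ converges vaguely to $f^*(t)$. As $\ell=\ell(t)<0$, we have $f^*(t,x)\ge\ell^2$. For $h=x_0N$ with fixed $x_0>0$ this yields
\[
\liminf_{\eps\to0}\,h\,\E[\ee^{\theta X_n};\,h\le X_n\le2h]\ge\frac\mu\sigma\,\ell^2x_0^2 .
\]
We choose $x_0=(2C_2\sigma/\mu)^{1/2}/|\ell|$. Then Proposition~\ref{P:expl}(b) gives $\FF\ge m^{-n-C_2x_0N}$ for small $\eps$. Since $x_0\to0$ as $t\uparrow2\pi$, the two bounds show that
\[
\lim_{\eps\downarrow0}\frac1N\log\frac1{\FF(p_c+\eps)}=\frac{2\pi\log m}{\mu}.
\]
This is \eqref{conj} with $K=2\pi\mu^{-1}(D/\gamma)^{1/2}\log m$, which is \eqref{Kformula}. \qed

\section{The explosion criterion -- Proof of Proposition~\ref{P:expl}}\label{S:expl}

\begin{proof}[Proof of (a)]
For $x\ge0$ the function $y\mapsto(y-x)^+$ is superadditive on $[0,\infty)$. Hence $\E(X_{n+1}-x)^+\ge m\,\E(X_n-Z-x)^+$. If $T_j$ is a sum of $j$ independent copies of $Z$, we obtain $\E X_j\ge m^j\E(X_0-T_j)^+$. Furthermore
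\[
m^j\E(x-T_j)^+=\tilde\E\big[\ee^{\theta T_j}(x-T_j)^+\big]\ge\ee^{\theta(x-2)}\,\tilde\PP(x-2\le T_j\le x-1).
\]
By Chebyshev's inequality there is $J\le Ch$ with $\tilde\PP(T_J\ge2h)\ge\frac12$. On this event the walk visits $[x-2,x-1]$ for each $x\in[h,2h]$, because its steps are at most one. Thus $\sum_{j\le J}\E X_j\ge cM(h)$. If $C_1$ is large, some $j\le J$ has $\E X_j\ge1+\frac1{m-1}$, and \eqref{sandwich} gives the claim.
\end{proof}

\begin{proof}[Proof of (b)]
We first show that there are $h_0,c,C$ with the following property. If $h\ge h_0$ and $M=M(h)\le C_1h$, then for some $j\le Ch$ the variable $X_j$ stochastically dominates a variable $X'$ with
\begin{equation}\label{doubling}
\E[\ee^{\theta X'};\,h/2\le X'\le h]\ge chM^2 .
\end{equation}

A measure $\rho$ on $(0,\infty)$ with $\eta=\int\ee^{-\theta x}\rho(\mathrm dx)\le1$ defines the law $\ee^{-\theta x}\rho+(1-\eta)\delta_0$, and smaller measures define stochastically smaller laws. Let $P$ be the transition operator of the walk $x\mapsto x-Z$ under $\tilde\PP$, killed below $h/4$. We keep only the events that exactly one or exactly two summands in \eqref{rec} are non-zero. This shows that one step of the recursion maps $\rho$ to a measure which is at least
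\[
P\Big(\frac{\Phi'(1-\eta)}m\rho+\frac{\Phi''(1-\eta)}{2m}\rho*\rho\Big)\ge\omega P\Big(\rho+\frac\sigma4\rho*\rho\Big),\qquad\omega=1-\frac1h,
\]
provided that $\eta\le1/(\sigma h)$ and $h$ is large.

Let $\rho_0$ be the restriction of $\ee^{\theta x}\PP(X_0\in\mathrm dx)$ to $[h,2h]$, and put
\[
\rho_j=(\omega P)^j\rho_0,\qquad\hat\rho_j=\frac\sigma4\sum_{i<j}(\omega P)^{j-i}(\rho_i*\rho_i).
\]
Let $J=\lceil8h/\mu\rceil$. For $j\le J+h$ the measure $\rho_j+\hat\rho_j$ has mass at most $Ch^3$ and lives on $[h/4,\infty)$, so the corresponding $\eta$ is exponentially small in $h$. By induction, $X_j$ dominates the law defined by $\rho_j+\hat\rho_j$.

For $i\le h/2$ the measure $\rho_i*\rho_i$ lives on $[h,4h]$ and has mass at least $M^2/4$. A walk started in $[h,4h]$ falls below $h/2$ within $J$ steps with probability at least $\frac12$. On its way it spends at least $h/4$ steps in $[h/2,h]$. Since $\omega^J\ge c$, we get $\sum_{j\le J+h}\hat\rho_j([h/2,h])\ge ch^2M^2$, and \eqref{doubling} follows.

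Now take $C_2$ so large that $cC_2\ge2$ and $(C_2/C_1)^{1/2}\ge\max\{h_0,4\}$. Let $M(h)\ge C_2/h$. Either (a) applies, or $h>(C_2/C_1)^{1/2}$ and \eqref{doubling} applies. In the second case $X'$ satisfies the hypothesis of (b) with $h/2$ in place of $h$, and its free energy $\FF'$ satisfies $\FF\ge m^{-Ch}\FF'$. After finitely many repetitions (a) applies. Hence $\FF\ge m^{-(2C+C_1)h}$, and it remains to take $C_2\ge2C+C_1$.
\end{proof}

\section{Invariant cones -- Proof of Proposition~\ref{P:cones}}\label{S:cones}

Let $\lambda\in[\theta/2,\theta]$ and $\beta=\beta(\lambda)=-\kappa'(\lambda)/(\sigma\kappa(\lambda))$, so that $\beta(\theta)=\mu/\sigma$. Suppose that $u=u_n(\lambda)<s_*-1$ and $u_n'(\lambda)<\infty$, and put $A=\kappa\Psi'(u)\ge\kappa\ge1$. From \eqref{urec} we find
\begin{align*}
(u_{n+1}'-\beta)-A(u_n'-\beta)-(\kappa-1)\beta&=\kappa\beta\big(\Psi'(u)-1-\sigma\Psi(u)\big)-q_n',\\
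Au_n-u_{n+1}&=\kappa\big(u\Psi'(u)-\Psi(u)\big)+q_n .
\end{align*}
The point is that the second line controls both the non-solvable part of $\Psi$ and the boundary layer in the first line. Indeed, $|q_n'|\le Cq_n$ by \eqref{layer}, and
\begin{equation}\label{psi}
|\Psi'(u)-1-\sigma\Psi(u)|\le C\big(u\Psi'(u)-\Psi(u)\big).
\end{equation}
For small $u$ this holds because the left side is $O(u^2)$ while $u\Psi'-\Psi\ge\sigma u^2/2$. For $u$ bounded away from zero we use in addition that $\Psi-u$ and $\frac12u(\Psi'-1)$ are at most $u\Psi'-\Psi$, coefficient by coefficient.

Consequently, for every sufficiently large $L$ the quantities $y_n^\pm(\lambda)=u_n'-\beta\pm Lu_n$ satisfy
\begin{equation}\label{cone}
y^+_{n+1}\le Ay_n^++(\kappa-1)\beta,\qquad y^-_{n+1}\ge Ay_n^-+(\kappa-1)\beta .
\end{equation}
We fix such an $L$ with $\mu/(\sigma L)<s_*-1$.

\begin{proof}[Proof of (a)]
If $y_n^+(\theta)<0$, then $a_n<s_*-1$ and $b_n<\mu/\sigma$. Since $\kappa(\theta)=1$, \eqref{cone} gives $y^+_{n+1}(\theta)<0$. Thus $\E X_n\le b_n$ stays bounded and $\FF=0$.
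\end{proof}

\begin{proof}[Proof of (b)]
Proposition~\ref{P:expl}(b), applied to $X_n$, gives $a_n\le\ee^{2\theta}+\sum_{i\ge1}C_22^{-i}$. By \eqref{urec} also $a_n\le s_*-1$. As in \cite{CEGM,CDHLS} we now move to $\lambda\in[\theta/2,\theta)$. There $u_n(\lambda)<s_*-1$, and $u_n'(\lambda)$ is bounded in $n$. If $y_k^-(\lambda)>0$ for some $k$, then \eqref{cone} gives $y_n^-(\lambda)\ge\kappa(\lambda)^{n-k}y_k^-(\lambda)\to\infty$, which is impossible. Hence $y_k^-(\lambda)\le0$, and we let $\lambda\uparrow\theta$.
\end{proof}

\section{The critical solution -- Proof of Proposition~\ref{P:crit}}\label{S:crit}

Let $p=p_c$. By Theorem~\ref{T:pc} and \eqref{A2} we have $0<p_c<1$. By \eqref{sandwich}, the set $\{p:\FF>0\}$ is the union of the sets $\{p:\E X_n>\frac1{m-1}\}$, which are open in $[0,1]$. Hence $\FF(p_c)=0$, and $a_n$ and $b_n$ are bounded by Proposition~\ref{P:cones}(b). Since $\Psi(a_n)\le a_{n+1}+1$, assumption \eqref{A1} gives $\sup_na_n<s_*-1$.

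If $d_k+La_k<0$ for some $k$, then by Lemma~\ref{L:p} the same holds for some $p>p_c$. This contradicts Proposition~\ref{P:cones}(a). Therefore
\begin{equation}\label{strip}
|d_n|\le La_n\qquad\text{for all }n .
\end{equation}
In particular $a_n>0$, since $a_n=0$ would give $d_n=-\mu/\sigma$.

\subsection{Entering the perturbative regime}

So far the critical solution could approach a non-trivial fixed point of \eqref{rec}, or some other invariant set far from $\delta_0$. We exclude this by a contraction argument for the transforms in a weighted supremum norm.

\begin{lemma}\label{L:small}
For $p=p_c$ we have $\inf_na_n=0$.
\end{lemma}

\begin{proof}
Suppose that $\inf_na_n>0$. For every $H>0$ we have $\ee^{\theta x}-1\le C_H(\ee^{\theta x/2}-1)+H^{-1}x\ee^{\theta x}$. As $b_n$ is bounded, it follows that $\inf_nu_n(\theta/2)>0$. Let
\[
\lambda_*=\sup\{\lambda:\ \sup\nolimits_nu_n(\lambda)<\infty\}\ge\theta .
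\]
For $0<\lambda<\lambda_*$ the number $U=\sup_nu_n(\lambda)$ satisfies $\kappa(\lambda)\Psi(U)\le U+1$. Since $\Psi(U)\ge\sigma U^2/2$ and $\kappa(\lambda)\ge\ee^{-\lambda}$, we obtain
\begin{equation}\label{Ubound}
U\le C\ee^\lambda,\qquad\Psi(U)\le C\ee^{2\lambda}.
\end{equation}
If $\lambda_*=\infty$, this implies $X_n\le1$ almost surely for all $n$. The law of $X_n$ for $p=1$ is absolutely continuous with respect to its law for $p=p_c>0$. Hence $\FF(1)=0$, contrary to \eqref{A2}.

Thus $\lambda_*<\infty$. By \eqref{Ubound}, \eqref{A1} and monotone convergence, the numbers $v_n=u_n(\lambda_*)$ lie in a compact subset of $(0,s_*-1)$. On any such compact set $\Psi(v)\le(1-\delta)v\Psi'(v)$ with some $\delta>0$. So every sequence $(w_n)$ in this set that solves
\begin{equation}\label{wrec}
w_{n+1}-\kappa(\lambda)\Psi(w_n)+q_n(\lambda)=0,\qquad n\ge0,
\end{equation}
for some $\lambda>0$ satisfies
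\begin{equation}\label{expanding}
w_{n+1}\le(1-\delta)\,\kappa(\lambda)\Psi'(w_n)\,w_n .
\end{equation}

The left side of \eqref{wrec} defines a holomorphic map from a neighbourhood of $(\lambda_*,v)$ in $\C\times\ell^\infty$ to $\ell^\infty$. Its derivative in $w$ at this point is $(g_n)\mapsto(g_{n+1}-\alpha_ng_n)$ with $\alpha_n=\kappa(\lambda_*)\Psi'(v_n)$. By \eqref{expanding}, the map $(g_n)\mapsto(g_{n+1}/\alpha_n)$ is a strict contraction for the equivalent norm $\sup_n|g_n|/v_n$. Hence the derivative is invertible. The implicit function theorem gives a solution $w(\lambda)\in\ell^\infty$ of \eqref{wrec} that is holomorphic in a disc around $\lambda_*$, is real for real $\lambda$, and has $w(\lambda_*)=v$.

For $\lambda<\lambda_*$ close to $\lambda_*$, both $w(\lambda)$ and $u(\lambda)$ solve \eqref{wrec} and take values in a compact subset of $(0,s_*-1)$. As $\Psi$ is increasing, one of them lies below the other for all $n$. Call them $w^-\le w^+$. By convexity and \eqref{expanding},
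\[
\frac{w^+_{n+1}-w^-_{n+1}}{w^-_{n+1}}\ge\frac1{1-\delta}\,\frac{w^+_n-w^-_n}{w^-_n}.
\]
These ratios are bounded, so they vanish and $u(\lambda)=w(\lambda)$.

Thus all $u_n$ extend holomorphically to one and the same disc around $\lambda_*$. The abscissa of convergence of the Laplace transform of a positive measure is a singular point \cite[Chapter~II, \S5]{Wi}. Hence $u_n(\lambda)=w_n(\lambda)$ for all real $\lambda$ in this disc, which contradicts the definition of $\lambda_*$.
\end{proof}

\subsection{Estimate for the remainder $R_n$}

The next lemma holds for any $p$. For $\xi=0$ it is a substitute for an exact third-order identity of \cite{CEGM,CDHLS}.

\begin{lemma}\label{L:R}
Suppose that $a_n$ lies in a fixed compact subset of $[0,s_*-1)$, that $b_n\le C$ and that $r_n<\infty$. Then for $0\le\xi\le1$
\[
|R_{n+1}(\xi)-A_nR_n(\xi)|\le C\big(1+(a_n+|d_n|)R_n(\xi)^{1/2}+\xi R_n(\xi)\big).
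\]
\end{lemma}

\begin{proof}
Let $\xi>0$ and write $u_n(\theta+\im\xi)=a_n-x+\im y$. Then $y=\xi b_n-\xi^3R_n$ and $|-x+\im y|\le\xi b_n$. Since $(1-\cos s)^2\le Cs(s-\sin s)$, the Cauchy--Schwarz inequality gives $0\le x\le C\xi^2R_n^{1/2}$.

We expand $\Psi$ around $a_n$, which is allowed because $|1+u_n(\theta+\im\xi)|\le1+a_n$. We expand $\kappa$ and $q_n$ around $\theta$. With $\Psi,\Psi',\Psi''$ evaluated at $a_n$, this gives
\[
\Im u_{n+1}(\theta+\im\xi)=\Psi'y-\Psi''xy-\mu\xi(\Psi-\Psi'x)-\xi q_n'(\theta)+O(\xi^3).
\]
Subtracting this from $\xi b_{n+1}=\xi(\Psi'b_n-\mu\Psi-q_n'(\theta))$ removes the boundary term and leaves
\[
R_{n+1}=A_nR_n+\xi^{-2}x\,(\Psi''b_n-\mu\Psi')-\Psi''xR_n+O(1).
\]
Since $\Psi''b_n-\mu\Psi'=\sigma d_n+O(a_n)$, the claim follows. For $\xi=0$ we pass to the limit.
\end{proof}

\subsection{Proof of Proposition~\ref{P:crit}}

For $H\ge1$ we have $x\ee^{\theta x}\le CH(\ee^{\theta x}-1)+H^{-2}x^3\ee^{\theta x}$. With \eqref{strip} this gives $\mu/\sigma\le CHa_n+6H^{-2}r_n$. Taking for $H$ a large multiple of $(1+r_n)^{1/2}$, we obtain
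\begin{equation}\label{alower}
a_n(1+r_n)^{1/2}\ge c .
\end{equation}
So $r_n$ is unbounded, by Lemma~\ref{L:small}. Whenever $r_n\ge1$, Lemma~\ref{L:R}, \eqref{strip} and \eqref{alower} give
\begin{equation}\label{Rcrit}
|R_{n+1}(\xi)-A_nR_n(\xi)|\le C\big(a_nr_n^{1/2}+\xi r_n\big).
\end{equation}
We use this with $\xi=0$, starting from an index at which $r_n$ is large. By induction, $r_{n+1}\ge(1+\frac\sigma2a_n)r_n$ from this index on. Hence for large $n$
\[
r_{n+1}^{1/2}-r_n^{1/2}\ge c,\qquad a_nr_n^{-1/2}\le C\big(r_n^{-1/2}-r_{n+1}^{-1/2}\big).
\]
It follows that $r_n\ge cn^2$ and $\sum_{j\ge n}a_jr_j^{-1/2}\le C/n$. By \eqref{Rcrit}, the product of the ratios $r_{n+1}/(A_nr_n)$ converges to a positive limit. So $D$ exists in $(0,\infty)$, and $\Pi_n\ge cn^2$.

Next we divide \eqref{Rcrit} by $\Pi_{n+1}$ and sum. For large $k$ and $n\ge k$ we get
\[
\frac{R_n(\xi)}{\Pi_n}\ge\frac{R_k(\xi)}{\Pi_k}-\frac Ck-Cn\xi .
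\]
Fix a large $k$ and take $\xi=c_1/n$ with a small $c_1>0$. For large $n$ the right side is at least $D/2$. Since $R_n(\xi)\le2b_n\xi^{-2}$, we conclude that $\Pi_n\le Cn^2$.

The last step follows \cite{CDHLS}. From $a_{j+1}\le\Psi(a_j)\le a_j+Ca_j^2$ we get $1/a_j\le1/a_n+C(n-j)$ for $j\le n$. Therefore
\[
c\log(1+cna_n)\le\sum_{n/2\le j\le n}a_j\le C\log\frac{\Pi_{n+1}}{\Pi_{\lceil n/2\rceil}}\le C .
\]
Thus $a_n\le C/n$, and $|d_n|\le C/n$ by \eqref{strip}. \qed

\section{The difference of two solutions -- Proof of Proposition~\ref{P:diff}}\label{S:diff}

Let $p=p_c+\eps$. A superscript $c$ marks quantities at $p_c$.

\subsection{The equation for the difference}

Suppose that $a_j<s_*-1$ for $j\le n$, and let $0<\lambda\le\theta$. The function $\tau_n(x)=\PP(X_n>x)-\PP(X_n^c>x)$ is non-negative, and $u_n(\lambda)-u_n^c(\lambda)=\lambda\int_0^\infty\ee^{\lambda x}\tau_n(x)\dd x$. By \eqref{urec},
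\[
u_{n+1}-u^c_{n+1}=B_n\,(u_n-u_n^c)-(q_n-q_n^c),\qquad B_n(\lambda)=\kappa(\lambda)\int_0^1\Psi'\big((1-s)u_n^c+su_n\big)\dd s .
\]
Since $\Phi'$ has non-negative coefficients, there is a probability measure $\chi_n$ on $[-1,\infty)$ with
\[
\int\ee^{-sx}\chi_n(\mathrm dx)=\frac{B_n(\theta-s)}{B_n(\theta)},\qquad0\le s<\theta .
\]
Its mean is $e_n=B_n'(\theta)/B_n(\theta)$. By monotone coupling, $(q_n-q_n^c)/\lambda$ is the transform of a non-negative measure on $[-1,0]$. We put
\[
\hat\Pi_n=\prod_{j<n}B_j(\theta),\qquad\varrho_n(\mathrm dx)=\frac{\ee^{\theta x}\tau_n(x)}{\eps\hat\Pi_n}\dd x\quad\text{on }(0,\infty).
\]
By uniqueness of Laplace transforms, $\varrho_{n+1}$ is the restriction of $\varrho_n*\chi_n$ to $(0,\infty)$. Thus the boundary layer acts on the difference only as an absorbing wall. This description is related to the open paths of \cite{CDDHLS}.

Let $P_n$ be the mass of $\varrho_n$, let $V_n$ be its first moment, and let $W_n=P_n+V_n$. Then
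\begin{equation}\label{ab}
a_n-a_n^c=\eps\theta\hat\Pi_nP_n,\qquad b_n-b_n^c=\eps\hat\Pi_n(P_n+\theta V_n).
\end{equation}
Since the absorbed mass lies in $[-1,0]$, we have
\begin{equation}\label{V}
0\le V_{n+1}-V_n-e_nP_n\le P_n-P_{n+1},\qquad W_{n+1}\le W_n+e_nP_n .
\end{equation}
By Lemma~\ref{L:p}, for fixed $n$ the quantities $P_n,V_n,W_n$ have finite limits $P_n^0,V_n^0,W_n^0$ as $\eps\to0$, and $P_n^0>0$.

\subsection{Estimate of the absorption}

Assume that $\eps$ is small, that $n\le\eps^{-1/2}$ and that
\begin{equation}\label{boot}
a_j-a_j^c\le\eps^{1/2},\qquad b_j-b_j^c\le1\qquad\text{for all }j\le n .
\end{equation}
By Proposition~\ref{P:crit}, the $a_j$ then stay in a compact subset of $[0,s_*-1)$, and $a_j\le C/j$. Moreover,
\begin{equation}\label{products}
\Pi_j^c\le\hat\Pi_j\le\Pi_j\le\Pi_j^c\exp\Big(C\sum_{i<j}(a_i-a_i^c)\Big)\le Cj^2\qquad\text{for }1\le j\le n+1 .
\end{equation}
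Differentiating $B_j$ and using \eqref{ab}, we obtain for $1\le j\le n$
\begin{equation}\label{drift}
|e_j|\le C\big(a_j+|d_j^c|+b_j-b_j^c\big)\le C\big(j^{-1}+\eps j^2W_j\big).
\end{equation}
Also $B_j(\theta-s)\ge\kappa(\theta-s)\ge1+\mu s$, and hence
\begin{equation}\label{ratio}
\int\ee^{-sx}\chi_j(\mathrm dx)\ge\frac{1+\mu s}{1+C/j}.
\end{equation}
We fix $H$ and then $k_0$ such that, for $j\ge k_0$ and $s=s_j=H/j$, we have $s_j<\theta$ and the right side of \eqref{ratio} is at least $1+1/j$. Put
\[
J_j=\int\big(1-\ee^{-s_j(x+1)}\big)\varrho_j(\mathrm dx)\le\min\{P_j,s_jW_j\}.
\]
The integrand is non-negative on $[-1,\infty)$ and decreases with $j$. Therefore
\[
J_{j+1}\le\int\big(1-\ee^{-s_j(x+1)}\big)(\varrho_j*\chi_j)(\mathrm dx)\le J_j-\frac{P_j-J_j}{j}.
\]
Summation gives the basic estimate
\begin{equation}\label{absorb}
\sum_{j=k}^l\frac{P_j}j\le\frac Ck\max_{k\le j\le l}W_j\qquad\text{for }k_0\le k\le l\le n .
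\end{equation}

\subsection{Proof of Proposition~\ref{P:diff}}

\textbf{Step 1: Bounds.} We choose first $k\ge k_0$ large, then $t_0\le1$ small, and then $\eps$ small. Constants $C$ do not depend on $k$, while $C_k$ may. We show by induction on $n\in[k,t_0\eps^{-1/2}]$ that \eqref{boot} holds and that $W_j\le2W_k$ for $k\le j\le n$. For $n=k$ this follows from Lemma~\ref{L:p}.

Suppose it holds for $n$. The sequence $P_j$ is non-increasing, so \eqref{absorb} on the interval $[j/2,j]$ gives $P_j\le C_k/j$ for $2k\le j\le n$. For $k\le j\le2k$ the same bound is trivial. By \eqref{drift} and \eqref{absorb},
\begin{equation}\label{sumdrift}
\sum_{j=k}^n|e_j|P_j\le\frac CkW_k+C_k\eps n^2 .
\end{equation}
As $W_k\to W_k^0>0$, our choices make this at most $W_k$. Then $W_{n+1}\le2W_k$ by \eqref{V}. By \eqref{ab} and \eqref{products},
\begin{equation}\label{abbound}
a_{n+1}-a^c_{n+1}\le C_k\eps n,\qquad b_{n+1}-b^c_{n+1}\le C_k\eps n^2 .
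\end{equation}
For small $t_0$ this closes the induction. Together with Proposition~\ref{P:crit} it proves \eqref{near}.

\textbf{Step 2: Convergence.} For $k\le l\le n\le t_0\eps^{-1/2}$, \eqref{V}, \eqref{drift} and $P_j\le C_k/j$ give
\[
|V_n-V_l|\le C_k\big(l^{-1}+\eps n^2\big).
\]
Letting $\eps\to0$, we see that $V_l^0$ converges to a limit $V_\infty$. Also $P_l^0\to0$. By \eqref{ab}, the limit $\gamma$ exists and equals $\theta V_\infty$.

If $n\eps^{1/2}\to t\in(0,t_0)$, the same estimate gives $\limsup|V_n-V_\infty|\le C_kt^2$. Furthermore, $\hat\Pi_n/\Pi_n=1+O(t^2)$ by \eqref{products} and \eqref{abbound}, and $|d_n^c|/(\eps\Pi_n)\le C/(\eps n^3)\to0$. Now \eqref{transversal} follows from \eqref{ab}.

\textbf{Step 3: Positivity.} For $x\ge-1$ we have $\ee^{-\theta x/2}\le1+Cx^-$. So \eqref{ratio} with $s=\theta/2$ shows that $\int x^-\chi_k(\mathrm dx)\ge c$ for large $k$. By \eqref{drift}, also $\int x^+\chi_k(\mathrm dx)\ge c$ and $|e_k|\le1$ for large $k$ and small $\eps$. Hence
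\[
V_{k+1}\ge\max\{cP_k,\,V_k-P_k\}\ge c'W_k,
\]
with $c'>0$ independent of $k$. From \eqref{V} and \eqref{sumdrift} we conclude that $V_\infty\ge(c'-C/k)W_k^0$. This is positive for large $k$. \qed

\section{Uniqueness of the scaling limit -- Proof of Proposition~\ref{P:limit}}\label{S:limit}

We treat both cases together and put $\eps=0$ when $\iota=0$. As before, $n=\lfloor Nt/\mu\rfloor$.

\subsection{Compactness}\label{SS:compact}

Let $z_0\ge0$ and suppose that $F_N(\cdot,z_0)$ is bounded on a bounded interval, uniformly in $N$. For $\Re\lambda>0$ we have $|u_n(\lambda)|\le\frac{|\lambda|}{\Re\lambda}u_n(\Re\lambda)$. So $|F_N(t,z)|\le(1+o(1))F_N(t,z_0)$ on bounded subsets of $\{\Re z\ge z_0\}$. For such $z$ and $\lambda=\theta-z/N$, \eqref{urec} and \eqref{layer} give
\begin{equation}\label{step}
u_{n+1}-u_n=\frac{\mu z}Nu_n+\frac\sigma2u_n^2-q_n(\theta)\big(1+O(N^{-1})\big)+O(N^{-3}).
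\end{equation}
Let $Q_N(t)=\frac{\sigma N}\mu\sum_{j<n}q_j(\theta)$, shifted so that it vanishes at a fixed point of the interval. This function is non-decreasing, and \eqref{step} with $z=z_0$ shows that it is bounded. Hence $(F_N,Q_N)$ satisfies \eqref{riccati} up to an error $O(1/N)$.

We apply Helly's theorem to $Q_N$ and the Arzel\`a--Ascoli theorem to $F_N+Q_N$. Along a subsequence, $Q_N(t)$ and $F_N(t,z)$ then converge for every $t$, for $\Re z>z_0$ and for $z=z_0$. The limit solves \eqref{riccati}.

\subsection{The initial condition}

Let $I=(0,\infty)$ if $\iota=0$. If $\iota=1$, let $I=(0,t_1)$ with $t_1$ so small that Proposition~\ref{P:diff} applies. On $I$ we have $F_N(t,0)\le C/t$, and $|\partial_zF_N|\le\sigma b_n/\mu\le C$ for $\Re z\ge0$. So, along a subsequence, $F_N$ converges on $I\times\{\Re z\ge0\}$ to a solution $F$ of \eqref{riccati}. The limit is holomorphic for $\Re z>0$, continuous up to the imaginary axis and real for real $z$. It satisfies
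\begin{equation}\label{Fbounds}
|F(t,z)|\le F(t,0)\le\frac Ct,\qquad|F(t,z)-F(t,0)|\le C|z| .
\end{equation}
We may also assume that $\Gamma_N(t)=\sigma D\Pi_n/(\mu N^2)$ converges to a function $\Gamma$. Since $\log A_n=\sigma a_n+O(a_n^2)$, we have $\Gamma'=F(\cdot,0)\Gamma$ almost everywhere, and $ct^2\le\Gamma(t)\le Ct^2$.

Fix $\eta>0$ and let $\xi=\eta/N$. By the definitions,
\[
\frac{\eta+\Im F_N(t,\im\eta)}{\Gamma_N(t)}=\eta^3\,\frac{R_n(\xi)}{D\Pi_n}-\eta\,\frac{N^2d_n}{D\Pi_n}.
\]
Put $g_j=R_j(\xi)/\Pi_j$. Lemma~\ref{L:R}, together with \eqref{near} or Proposition~\ref{P:crit}, gives
\[
|g_{j+1}-g_j|\le C(j^{-2}+\eps j+\xi)(1+g_j),\qquad1\le j\le n .
\]
For $t\le1$ it follows that $g_j\le C_\eta$ and $|g_n-g_k|\le C_\eta(k^{-1}+t)$ for $k\le n$. We let $N\to\infty$ and then $k\to\infty$, using Lemma~\ref{L:p}. This gives $\limsup|g_n-D|\le C_\eta t$. In addition, $\limsup|N^2d_n/(D\Pi_n)-\iota|\le Ct^2$. This is \eqref{transversal} if $\iota=1$, and it follows from Proposition~\ref{P:crit} if $\iota=0$. Therefore
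\begin{equation}\label{initial}
\lim_{t\to0}\frac{\eta+\Im F(t,\im\eta)}{\Gamma(t)}=\eta(\eta^2-\iota),
\end{equation}
and by symmetry this holds for all real $\eta$.

\subsection{Identification of the limit}

We now show that \eqref{riccati}, \eqref{Fbounds} and \eqref{initial} determine $F$, although $Q$ is unknown. Up to scaling, \eqref{riccati} is the Riccati equation for the Weyl function of a Schr\"odinger operator, and the equation for $f$ is Simon's $A$-equation \cite{Si}. Our argument is modelled on proofs of the Borg--Marchenko theorem such as \cite{Be}.

For $\Re z\ge0$ we define the integrating factor
\[
U(t,z)=\Gamma(t)^{-1/2}\exp\Big(\frac12\int_0^t\big(F(s,0)-F(s,z)\big)\dd s\Big).
\]
Then $\partial_tU=-\frac12FU$. By \eqref{Fbounds} we have $0\le\Re(F(s,0)-F(s,z))\le C\min\{|z|,1/s\}$, so that
\begin{equation}\label{Ugrowth}
\Gamma(t)^{-1/2}\le|U(t,z)|\le C_t(1+|z|)^C .
\end{equation}
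Let $z=\im\eta$ and $G=\eta+\Im F$. As $Q$ is real, \eqref{riccati} gives $\partial_tG=G\,\Re F$. So $|U|^2G$ is constant in time, and by \eqref{initial}
\begin{equation}\label{wronskian}
|U(t,\im\eta)|^2\big(\eta+\Im F(t,\im\eta)\big)=\eta(\eta^2-\iota).
\end{equation}
It follows that
\[
\partial_t\Big(\ee^{zt}\,\frac{\overline U}{U}\Big)=\im G\,\ee^{zt}\,\frac{\overline U}U=-z(z^2+\iota)\,\frac{\ee^{zt}}{U^2}.
\]
Now $\overline U/U\to1$ as $t\to0$, and $\overline{U(t,z)}=U(t,-z)$. Hence, on the imaginary axis,
\begin{equation}\label{reflection}
U(t,-z)=U(t,z)\Big(\ee^{-zt}-z(z^2+\iota)\int_0^t\frac{\ee^{-z(t-s)}}{U(s,z)^2}\dd s\Big).
\end{equation}
The right side is holomorphic for $\Re z>0$, continuous up to the axis, and of polynomial growth by \eqref{Ugrowth}. By Morera's theorem, \eqref{reflection} extends $U(t,\cdot)$ to an entire function of polynomial growth. So $U(t,\cdot)$ is a polynomial.

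By \eqref{wronskian} and \eqref{Fbounds}, $|U(t,\im\eta)|/|\eta|\to1$ as $|\eta|\to\infty$. Since $U>0$ for $z\ge0$, we conclude that $U(t,z)=z+\ell(t)$ with $\ell=\Gamma^{-1/2}$. Then $F=-2\ell'/(z+\ell)$ for almost every $t$, and \eqref{wronskian} becomes
\[
2\ell'+\ell^2+\iota=0,\qquad\ell(0+)=\infty .
\]
Thus $\ell$ is the function in \eqref{explicit}, and $F=F^*$ for almost every $t\in I$.

By \eqref{riccati}, $Q-Q^*$ is then constant almost everywhere. As $Q$ is monotone and $Q^*$ is continuous, it is constant on all of $I$, and $F=F^*$ for every $t\in I$. The limit does not depend on the subsequence. This proves (a), and (b) for small $t$.

\subsection{Continuation up to $t=2\pi$}

Let $\iota=1$, fix $t_2\in I$ and $T\in(t_2,2\pi)$, and put
\[
z_0=1+|\ell(T)|,\qquad M=\max_{t_2\le t\le T}F^*(t,z_0).
\]
Let $t_N$ be the first time in $[t_2,T]$ at which $F_N(\cdot,z_0)>M+1$, and $t_N=T$ if there is none. By \eqref{step}, up to this time $F_N(\cdot,z_0)$ increases by at most $C/N$ per step. In particular it is bounded on $[t_2,t_N]$.

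Along a subsequence $t_N\to t_\infty$, and Section~\ref{SS:compact} yields a limit $(F,Q)$ on $[t_2,t_\infty)$ with $F(t_2)=F^*(t_2)$. By \eqref{fN}, for $z>z_0$ the function $F(t,\cdot)$ is the Laplace transform of a non-negative measure $f(t)$ on $[0,\infty)$. Variation of constants in \eqref{riccati} gives
\[
F(t,z)=\ee^{z(t-t_2)}F(t_2,z)+\frac12\int_{t_2}^t\ee^{z(t-s)}F(s,z)^2\dd s-\int_{t_2}^t\ee^{z(t-s)}\dd Q(s).
\]
The last integral is the transform of a non-negative measure on $(-\infty,0]$. Let $\mathcal T_r$ be translation to the left by $r$. Then
\begin{equation}\label{mild}
f(t)=\mathcal T_{t-t_2}f(t_2)+\frac12\int_{t_2}^t\mathcal T_{t-s}\big(f(s)*f(s)\big)\dd s\qquad\text{on }(0,\infty),
\end{equation}
and at $x=0$ the left side is at most the right side. By Fubini's theorem, the right side has no atom at $0$ for almost every $t$. For these $t$, \eqref{mild} holds on $[0,\infty)$. It also holds for $f^*$.

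The norm $\|g\|=\int_{[0,\infty)}\ee^{-(z_0+1)x}|g|(\mathrm dx)$ is submultiplicative under convolution, $\mathcal T_r$ has norm at most $\ee^{(z_0+1)r}$, and $\|f\|$ and $\|f^*\|$ are bounded. Gronwall's inequality therefore gives $f(t)=f^*(t)$ for almost every $t$. As before, $Q-Q^*$ is constant on $[t_2,t_\infty)$. Then \eqref{riccati} gives $F=F^*$ on this interval for all $z\ge z_0$.

In particular $F(\cdot,z_0)\le M$. Since $F_N(\cdot,z_0)$ increases at a bounded rate, it follows that $\limsup F_N(t_N,z_0)\le M$, also if $t_\infty=t_2$. Hence $t_N=T$ for large $N$, and $F_N\to F^*$ on $[t_2,T)$ for $z\ge z_0$. As $T<2\pi$ was arbitrary, this proves (b). \qed

\section{Appendix: Proof of Theorem~\ref{T:counter}}

Let $Z=1$ and $Y=2$. For small $\delta,\eta>0$ we put
\[
\PP(\nu=k)=\eta\,(1+\delta)^{-k}k^{-5}\qquad\text{for }k\ge3,
\]
and give the remaining mass to $\nu=2$. Then $s_*=1+\delta$, $\theta=\log m$, $\kappa(\lambda)=\ee^{\theta-\lambda}$ and $\beta=1/\sigma$.

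For fixed $\delta$, the function $\Psi$ converges in $C^3[0,\delta]$ to $u+u^2/2$ as $\eta\to0$. So, if $\eta$ is small in terms of $\delta$, then $\beta>\frac12$ and \eqref{psi} holds on $[0,\delta]$ with an absolute constant. Consequently \eqref{cone} holds with an absolute constant $L\ge1$. The additional condition on $L$ imposed after \eqref{cone} is not needed here.

Define $p_*$ by $p_*(\ee^{2\theta}-1)=\delta$. For $p>p_*$ we have $a_0>s_*-1$ and hence $a_1=\infty$. Proposition~\ref{P:cones}(b) gives $\FF(p)>0$.

Now let $p=p_*+\eps$ with $\eps\ge0$ small, and define $\lambda$ by $u_0(\lambda)=p(\ee^{2\lambda}-1)=\delta$. Then $0\le\theta-\lambda\le C\eps$. Put $w_n=u_n'(\lambda)+Lu_n(\lambda)$. Consider first the binary tree, that is $\eta=\eps=0$, for which $p=\delta/3$. There $u_1(\lambda)=2\delta/3+O(\delta^2)$. Also $w_2=O(\delta^2)$, because $X_2>0$ requires two non-zero leaves. We fix $\delta<\frac12$ so small that
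\[
u_1(\lambda)<\delta,\qquad w_2<\delta/2 .
\]
By \eqref{urec} and the convergence of $\Psi$, these inequalities persist for small $\eta$ and $\eps$. We fix such an $\eta>0$.

As long as $w_n<\delta$, we have $u_n(\lambda)<s_*-1$ and $y_n^+=w_n-\beta<0$. Since $A\ge\kappa$, \eqref{cone} gives
\[
w_{n+1}\le\beta+\kappa(w_n-\beta)+(\kappa-1)\beta=\kappa w_n\le\ee^{C\eps}w_n .
\]
For $\eps=0$ it follows that $\E X_n\le w_n<\delta$ for all $n\ge2$. So $\FF(p_*)=0$ and $p_c=p_*\in(0,1)$. For $\eps>0$ the same bound holds for $2\le n\le c/\eps$, and \eqref{sandwich} gives $\FF(p_c+\eps)\le m^{-\lfloor c/\eps\rfloor}$. \qed

\end{document}
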